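\documentclass[11pt,twoside,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{mathptmx}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\LL}{\mathbb L}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathbf A}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\UU}{\mathcal U}
\newcommand{\BB}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\newcommand{\Pts}{\mathcal P}
\newcommand{\mm}{\mathfrak m}

\title{Weak approximation for almost all quartic double solids}
\author{Claude}
\date{Autonomous unpublished manuscript}

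\begin{document}

\begin{abstract}
We prove that for every $n\geq 3$, almost all double covers of $\PP^n_\Q$ branched along a quartic satisfy the Hasse principle and weak approximation. Thus Colliot-Th\'el\`ene's conjecture holds for $100\%$ of quartic double solids. The main step is a criterion for weak approximation which is valid over any number field.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $X$ be a smooth projective rationally connected variety over a number field $k$. Colliot-Th\'el\`ene (\cite{CT03}) conjectured that $X(k)$ is dense in the Brauer--Manin set of $X$. The descent method (\cite{CTS87}; see \cite{HS13} and \cite{Wei16} for open varieties) replaces $X$ by torsors over it whose arithmetic is simpler. When the geometric Picard group is generated by a hyperplane class, the universal torsor is just the cone over $X$, and nothing is gained.

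In this paper we study one of the basic families of this kind, the del Pezzo varieties of degree two
$$X_F:\quad w^2=F(x_0,\dots,x_n),\qquad \deg F=4,\quad n\geq 3 .$$
For $n=3$ these are the quartic double solids, and a very general one is not stably rational over $\mathbb C$ (\cite{Voi15}). The Brauer group of a smooth $X_F$ is constant, so the conjecture predicts that $X_F(k)$ is dense in $X_F(\A_k)$. We call this property weak approximation. It includes the Hasse principle.

For del Pezzo varieties of degree four the conjecture is now known in dimension at least four (\cite{Wei26}). Much less is known in degree two. The circle method needs many variables (see \cite{DW26}, \cite{FY26}). For surfaces of degree two with a general rational point, Demeio, Streeter and Winter (\cite{DSW24}) proved weak approximation outside a finite set of places which depends on the surface and on the point. There are also statistical results, prompted by a conjecture of Poonen and Voloch (\cite{PV04}). Browning, Le Boudec and Sawin (\cite{BLS23}) proved the Hasse principle for almost all Fano hypersurfaces of dimension at least three, and Frei and Sofos (\cite{FS26}) proved it for random conic bundles. An argument by averaging produces only finitely many points on each variety, so by itself it does not give weak approximation at even one place.

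Let $V$ be the affine space over $\Z$ of quartic forms in $n+1$ variables, and let $N=\binom{n+4}{4}$ be its dimension. Section 1 is devoted to the following theorem. The important feature is that the places outside $S$ may be places of bad reduction: only a subset of codimension two of $V$ has to be avoided, and the integral model need not be regular.

\begin{theorem}\label{thm:A}
Let $n\geq 3$. There are a constant $M_0$ and a closed subscheme $Z\subset V$, with $Z_\Q$ of codimension at least $2$ in $V_\Q$, which have the following property. Let $k$ be a number field and $S$ a finite set of places containing the archimedean places and the places above the primes $p\leq M_0$. Let $F\in V(\OO_{k,S})$ be such that $X=X_F$ is smooth over $k$. Assume that for every $v\notin S$:

1) the reduction of $F$ modulo $v$ is not in $Z$;

2) some point of $X(k)$ reduces modulo $v$ to a point with $w\neq 0$.\\
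Then the closure $\Sigma$ of $X(k)$ in $\prod_{v\in S}X(k_v)$ is open, and the closure of $X(k)$ in $X(\A_k)$ is $\Sigma\times\prod_{v\notin S}X(k_v)$.
\end{theorem}

In Section 2 we combine this with a second moment estimate and obtain our main result. Let $|F|$ be the largest absolute value of a coefficient of $F$.

\begin{theorem}\label{thm:B}
Let $n\geq 3$. For all but $o(H^N)$ of the forms $F\in V(\Z)$ with $|F|\leq H$, the variety $X_F$ is smooth and $X_F(\Q)$ is dense in $X_F(\A_\Q)$. Moreover $X_F(\A_\Q)\neq\emptyset$ for a positive proportion of these forms.
\end{theorem}

The exceptional set does not depend on the places at which one approximates, nor on the precision.

We use two known constructions of points. The first gives the unirationality of del Pezzo surfaces of degree two (\cite{Man86}, \cite{STV14}). The second is the map $(P,Q)\mapsto 2P-Q$ of \cite{DSW24}. The idea of combining two unirational parametrizations so as to reach all local points comes from Swinnerton-Dyer (\cite{SD01}) and from \cite{DSW24}, and simple connectedness enters as in \cite{CZ17}. Averaging the number of points of bounded height over the coefficients is the approach of \cite{BLS23}. The new ingredients are these. The composites of five involutions $Q\mapsto 2P-Q$ move a rational point freely at one place while nearly fixing it at finitely many others. One such involution moves a point out of the residue class of a node, however deep the node is. Condition 2) of Theorem \ref{thm:A} can be obtained at all places at once from the second moment.

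We do not prove the conjecture for every $X_F$. The hypothesis $n\geq3$ is needed at the nodes: we use a tangent line to the quartic which passes through the node and is defined over the residue field, and for $n=2$ there are in general only six such lines over the algebraic closure.

\section{The proof of Theorem 0.1}

Throughout, $n\geq 3$, and $2$ is invertible in all fields. We view $X=X_F$ inside the total space $\LL$ of $\OO(2)$ on $\PP^n$. Its points are the pairs $(x,w)$ with $x\neq0$, up to $(x,w)\sim(\lambda x,\lambda^2w)$. Let $\pi:X\to\PP^n$ be the projection, $B=\{F=0\}$ the branch divisor, $R=\{w=0\}$ the ramification divisor, and $X^\circ$ the smooth locus of $X$. The singular points of $X$ are the points above the singular points of $B$. Let $\XX\to V$ be the universal family over $\Z[1/2]$. We write $\partial_u$ for the derivative in the direction of a vector $u$.

We first define the maps which will be used. Let $P=(x,w)\in X\setminus R$, and let $u$ be a vector. Completing the square, we can write uniquely
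\begin{equation}\label{eq:abcd}
F(sx+u)=(ws^2+as+b)^2+cs+d,
\end{equation}
where $a,b,c,d$ are forms in $u$ of degrees $1,2,3,4$. If $c(u)\neq0$, then $u$ is not proportional to $x$, and $s=-d/c$ gives the point
$$\gamma_P(u)=(cu-dx,\ wd^2-acd+bc^2)\in X .$$

Let $\Omega\subset X\times X$ be the open set of pairs $(P,Q)$ such that $\pi(P)\neq\pi(Q)$ and the line $\ell$ through these two points meets $B$ in four distinct points. Then $E_\ell=\pi^{-1}(\ell)\subset X^\circ$ is a smooth curve of genus one. We define
$$\varphi(P,Q)=\iota_P(Q)=2P-Q\in E_\ell .$$
There is an explicit formula. Let $P=(x,w)\notin R$ and $Q=(u,w')$. On the curve $Y^2=F(sx+u)$, the function $z=Y+ws^2+as+b$ has polar divisor $2P$, so $\iota_P$ exchanges the two points in each fibre of $z$. By \eqref{eq:abcd} we have $z^2-2z(ws^2+as+b)-cs-d=0$, which is quadratic in $s$. The point $Q$ has $s=0$. Therefore
\begin{equation}\label{eq:phi}
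\varphi(P,Q)=\bigl(s'x+u,\ z-ws'^2-as'-b\bigr),\qquad z=w'+b,\quad s'=-\frac aw-\frac{c}{2wz}.
\end{equation}
So the rational map $\varphi$ is also regular at every pair with $\pi(P)\neq\pi(Q)$, $w\neq0$ and $z\neq0$.

In characteristic zero, a general line through $\pi(y)$ is transversal to $B$, for any $y\in X^\circ$. Looking at the curves $E_\ell$ over these lines, we get the following facts.

\smallskip
(F1) Let $y\in X^\circ$. The map $A\mapsto\varphi(A,y)$ is dominant. For general $A$ we have $(A,y)\in\Omega$, and the images under $\pi$ of $A$, $y$ and $Q=\varphi(A,y)$ are distinct. In particular $(A,Q)\in\Omega$ and $\varphi(A,Q)=y$.

(F2) Let $A\in X^\circ$. Then $\iota_A$ is a birational involution, and for general $y$ both $(A,y)$ and $(A,\iota_A(y))$ lie in $\Omega$.
\smallskip

Finally, for $P\in X\setminus R$ we put
$$\rho_P(u,u')=\gamma_{\gamma_P(u)}(u'),\qquad \sigma_P=\varphi\circ(\rho_P\times\rho_P),\qquad \theta_P=\varphi\circ(\sigma_P\times\sigma_P).$$
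The source of $\rho_P$ is $\Aff^{2n+2}$, and that of $\theta_P$ is $\Aff^r$ with $r=8n+8$. We say that a composite of the maps $\gamma$ and $\varphi$ is \emph{defined} at a point if each $\gamma$ is applied where $w\neq 0$ and $c\neq0$, and each $\varphi$ is applied on $\Omega$. These are open conditions in the universal family over $\Z[1/2]$, and the composite is a morphism on the resulting open subscheme.

Call a form $F$ over a field of characteristic zero \emph{mild} if the following conditions hold over an algebraic closure.

\smallskip
(M1) $B$ is smooth, or its only singular point is an ordinary double point.

(M2) For every $P\in X\setminus R$, the cubic form $c$ in \eqref{eq:abcd} is not zero.

(M3) If the vector $e$ represents a singular point of $B$, then the variety
$$W=\{(\xi,\alpha):\ F(\xi)=\partial_eF(\xi)=0,\ \ \tfrac12\partial_e^2F(\xi)=\alpha^2\neq0\}$$
is nonempty and irreducible.

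\begin{lemma}\label{lem:codim}
The forms which are not mild lie in a closed subset of $V_\Q$ of codimension at least $2$.
\end{lemma}

\begin{proof}
The three conditions are constructible. The singular forms make up an irreducible hypersurface, whose general member satisfies (M1).

Let $P\in X\setminus R$. Choose coordinates $(x_0,u)$, with $u=(x_1,\dots,x_n)$, such that $\pi(P)=(1:0:\dots:0)$. Then \eqref{eq:abcd} reads
\begin{equation}\label{eq:normal}
F=q(x_0,u)^2+x_0c(u)+d(u)
\end{equation}
with $q$ quadratic. So the forms which violate (M2) depend on at most
$$n+\tbinom{n+2}{2}+\tbinom{n+3}{4}=N+n-\tbinom{n+2}{3}\leq N-2$$
parameters.

It remains to check (M3) for a general singular form. Take $e=(1,0,\dots,0)$ and write $F=x_0^2q_2(u)+x_0q_3(u)+q_4(u)$, with $q_2$ nondegenerate. Eliminating $x_0$ and scaling $\alpha$ to $1$, we see that $W$ is the product of $\mathbb G_m$ and the divisor $q_3^2-4q_4=0$ on the irreducible affine quadric $q_2=1$. On this quadric, the linear system spanned by $q_3^2$ and all quartic forms has no base point and defines a quasi-finite map. The quadric has dimension $n-1\geq2$. By Bertini's theorem (\cite[Th\'eor\`eme 6.3]{Jou83}), the divisor is nonempty and irreducible for general $q_4$.
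\end{proof}

We define $Z$ to be the closure in $V$ of the closed subset given by Lemma \ref{lem:codim}.

\begin{lemma}\label{lem:dom}
Let $F$ be mild and $P\in X\setminus R$. Then $\rho_P$ is defined on a nonempty open set and is dominant.
\end{lemma}

\begin{proof}
We work over an algebraically closed field, in the coordinates of \eqref{eq:normal}. By (M2), $c\neq0$. Suppose that $c$ and $d$ have a nonconstant common factor $h$. Then $F=q^2+hh'$ with $h'$ nonconstant, and the scheme $\{q=h=h'=0\}$ is contained in the singular scheme of $B$. As $n\geq3$, it has positive dimension or length at least $6$. This contradicts (M1).

Hence $x_0c+d=0$ is an integral quartic hypersurface $\Gamma_P$. It is singular at $\pi(P)$, and it is the closure of the image of $\pi\circ\gamma_P$. It is not contained in $B$, because $\pi(P)\notin B$. So for general $u$ the point $Q=\gamma_P(u)$ is not in $R$, and all of the above applies to $Q$. In particular $\rho_P$ is defined somewhere.

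If $\rho_P$ were not dominant, the closure of the image of $\pi\circ\rho_P$ would be an irreducible hypersurface $\Gamma$, equal to $\Gamma_Q$ for general $Q=\gamma_P(u)$. Then $\Gamma$ would be singular at all these points $\pi(Q)$, that is, along the hypersurface $\Gamma_P$. This is absurd.
\end{proof}

\begin{lemma}\label{lem:irr}
Let $F$ be mild. For $i=1,2$, let $f_i:Y_i\dashrightarrow X$ be a dominant rational map, with $Y_i$ geometrically integral. Then $\varphi\circ(f_1\times f_2)$ is dominant and its generic fibre is geometrically irreducible.
\end{lemma}

\begin{proof}
We may work over $\mathbb C$. Dominance is clear from (F1).

The variety $X^\circ$ is simply connected. Indeed, a general plane meets $B$ in a smooth curve, so by Zariski's theorems (\cite[Chapter 4]{Dim92}) the group $\pi_1(\PP^n\setminus B)$ is generated by a meridian of $B$. Hence $\pi_1(X\setminus R)$ is generated by the square of this loop, which is a meridian of $R$. The surjection $\pi_1(X\setminus R)\to\pi_1(X^\circ)$ kills it.

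Let $K=\mathbb C(X\times X)\subset\mathbb C(Y_1\times Y_2)$, and let $L$ be the algebraic closure of $\varphi^*\mathbb C(X)$ in $\mathbb C(Y_1\times Y_2)$. Suppose that $L\neq\varphi^*\mathbb C(X)$. By purity of the branch locus, $L$ is ramified along a prime divisor $D\subset X^\circ$. The birational involution $j(P,Q)=(P,\varphi(P,Q))$ of $X\times X$ exchanges $\varphi$ and the second projection. Let $\nu$ be the valuation of $K$ which corresponds under $j$ to the divisor $X\times D$. Under $j$, the extension $LK/K$ becomes the pull-back of the cover $L$ by the second projection. So it is ramified at $\nu$.

By (F1), the first projection and $\varphi$ both map $X\times D$ dominantly to $X$. So the centre of $\nu$ on $X\times X$ lies above the generic point of each factor. Let $X_i$ be the normalization of $X$ in the algebraic closure of $\mathbb C(X)$ in $\mathbb C(Y_i)$. Then $X_1\times X_2\to X\times X$ is finite \'etale above the centre of $\nu$, so $\nu$ is unramified in $\mathbb C(X_1\times X_2)$. The general fibres of $Y_1\times Y_2\dashrightarrow X_1\times X_2$ are irreducible. Hence $\mathbb C(X_1\times X_2)$ is the algebraic closure of $K$ in $\mathbb C(Y_1\times Y_2)$, and it contains $LK$. This is a contradiction.
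\end{proof}

\begin{lemma}\label{lem:finite}
There is a constant $M_0\geq 2$, depending only on $n$, such that the following holds for every finite field $\kappa$ of characteristic $p>M_0$ and every $F\in V(\kappa)\setminus Z(\kappa)$.

i) The set $(X\setminus R)(\kappa)$ is not empty. For $P$ in this set and $y\in X^\circ(\kappa)$, there is $t\in\kappa^r$ at which $\theta_P$ is defined and smooth, with $\theta_P(t)=y$.

ii) For $Q,y\in X^\circ(\kappa)$, there is a point of $X^\circ(\kappa)^3$ at which the map $(A_1,A_2,A_3)\mapsto\iota_{A_3}\iota_{A_2}\iota_{A_1}(Q)$ is defined and smooth, with value $y$.

iii) If $e\in\kappa^{n+1}$ represents a singular point of $B$, there is $\xi\in\kappa^{n+1}$ representing a smooth point of $B$, such that $\partial_eF(\xi)=0$ and $\frac12\partial_e^2F(\xi)$ is a nonzero square.
\end{lemma}

\begin{proof}
For fixed $n$, the assertion about $\kappa$ involves only the $\kappa$-points of finitely many schemes and morphisms of finite type over $\Z$. So it is a first-order sentence in the language of rings. An ultraproduct of finite fields whose characteristics tend to infinity has characteristic zero and is pseudo-algebraically closed, by the Lang--Weil estimates (see \cite{Ax68}). It is therefore enough to prove the assertion for a field $\kappa$ of characteristic zero over which every nonempty geometrically irreducible variety has a rational point. Then $F$ is mild, $(X\setminus R)(\kappa)\neq\emptyset$, and iii) follows from (M1) and (M3).

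For $i=1,2$, let $g_i:Y_i\to X^\circ$ be a smooth morphism with geometrically irreducible generic fibre. We claim that $\varphi\circ(g_1\times g_2)$ takes any value $y\in X^\circ(\kappa)$ at a $\kappa$-point where it is defined and smooth. There is a dense open set $X'\subset X^\circ$ over which the fibres of $g_1$ and $g_2$ are nonempty and geometrically irreducible. So $X'(\kappa)\subset g_i(Y_i(\kappa))$. By (F1) we can choose $A\in X'(\kappa)$ such that $Q'=\varphi(A,y)$ lies in $X'$, and $(A,y)$ and $(A,Q')$ lie in $\Omega$. Then $\varphi(A,Q')=y$. The map $\varphi$ is smooth at $(A,Q')$, because $\iota_A$ is a local isomorphism at $Q'$. This proves the claim.

By Lemmas \ref{lem:dom} and \ref{lem:irr} and by (F1), the maps $\sigma_P$ and $(A_1,A_2)\mapsto\varphi(A_2,\varphi(A_1,Q))$ have geometrically irreducible generic fibres. Restrict them to the open sets where they are defined and smooth. For i), apply the claim with $g_1=g_2=\sigma_P$. For ii), take for $g_1$ the identity of $X^\circ$ and for $g_2$ the second map.
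\end{proof}

In the next two lemmas, $K$ is a finite extension of $\Q_p$ with $p>M_0$, with ring of integers $\OO$, maximal ideal $\mm$ and residue field $\kappa$. The form $F\in V(\OO)$ is nonsingular over $K$, and its reduction $\bar F$ is not in $Z$. Let $X(K)^\circ$ be the open set of points of $X(K)$ which reduce to a smooth point of $X_{\bar F}$.

\begin{lemma}\label{lem:node}
For every $Q\in X(K)\setminus R$ there is $A\in X(K)^\circ$ such that $\varphi$ is regular at $(A,Q)$ and $\varphi(A,Q)\in X(K)^\circ$.
\end{lemma}

\begin{proof}
Suppose first that $Q\in X(K)^\circ$. By part ii) of Lemma \ref{lem:finite}, there is a smooth $\kappa$-point $\bar A$ with $(\bar A,\bar Q)\in\Omega$. Any lift $A$ of $\bar A$ will do.

Otherwise $Q=(u,w')$, where $u\in\OO^{n+1}$ is primitive, its reduction $e$ represents a singular point of $\bar F=0$, and $0\neq w'\in\mm$. Let $\bar\xi$ be given by part iii) of Lemma \ref{lem:finite}. At $\bar\xi$, the differential of $\bar F$ is nonzero and vanishes on $e$, while that of $\partial_e\bar F$ does not vanish on $e$. So these two differentials are independent. By Hensel's lemma, $\bar\xi$ lifts to $\xi\in\OO^{n+1}$ with $F(\xi)=\partial_uF(\xi)=0$. Put $x=\xi-u$. Since $sx+u=s\xi+(1-s)u$, we have
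$$F(sx+u)=(s-1)^2\Bigl(\tfrac12\partial_u^2F(\xi)\,s^2+\partial_\xi F(u)\,s(1-s)+F(u)(1-s)^2\Bigr).$$
Here $\partial_\xi F(u)$ and $F(u)$ lie in $\mm$, and $\frac12\partial_u^2F(\xi)$ reduces to a nonzero square. Hence the leading coefficient is $F(x)=w^2$ with $w\in\OO^\times$, and
$$F(sx+u)=w^2(s-1)^2(s^2+2\beta s+\omega^2),\qquad \beta\in\mm,\quad \omega=w'/w\in\mm .$$
As $\omega\neq0$, we can choose the sign of $w$ so that $\omega\neq\beta$. Let $A=(x,w)\in X(K)^\circ$.

Put $\delta=\omega^2-\beta^2$. We have the identity
$$(s-1)^2(s^2+2\beta s+\omega^2)=\Bigl((s-1)(s+\beta)+\frac\delta2\Bigr)^2-\delta(1+\beta)(s-1)-\frac{\delta^2}{4}.$$
So in \eqref{eq:abcd} we have $a=w(\beta-1)$, $b=w(\delta/2-\beta)$ and $c=-w^2\delta(1+\beta)$. In \eqref{eq:phi} we get
$$z=\tfrac12w(\omega-\beta)(2+\omega+\beta)\neq0,\qquad s'=1-\beta+\frac{(1+\beta)(\omega+\beta)}{2+\omega+\beta}\equiv1\pmod{\mm}.$$
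Thus $\varphi$ is regular at $(A,Q)$, and $\pi(\varphi(A,Q))=s'x+u$ reduces to $\bar\xi$. This is a smooth point of $\bar F=0$, so $\varphi(A,Q)\in X(K)^\circ$.
\end{proof}

For $P\in X\setminus R$, define a rational map $\Theta_P:\Aff^{5r}\times X\dashrightarrow X$ by
$$\Theta_P(t_1,\dots,t_5;Q)=\iota_{\theta_P(t_5)}\circ\dots\circ\iota_{\theta_P(t_1)}(Q).$$

\begin{lemma}\label{lem:five}
Let $P\in X(K)$ reduce to a point with $w\neq0$, and let $Q\in X(K)\setminus R$. Let $U\subset X(K)$ be a nonempty open set. Then there is $t\in K^{5r}$ such that $\Theta_P$ is regular at $(t;Q)$ and $\Theta_P(t;Q)\in U$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:node} there is $A_1\in X(K)^\circ$ such that $\varphi$ is regular at $(A_1,Q)$, with value $Q'\in X(K)^\circ$. Take $y\in U\setminus R$. In the same way we find $A_5\in X(K)^\circ$ with $y'=\varphi(A_5,y)\in X(K)^\circ$. This remains true if $y$ is moved slightly. By (F2) we may thus assume that $(A_5,y)$ and $(A_5,y')$ lie in $\Omega$, so that $\varphi(A_5,y')=y$.

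By part ii) of Lemma \ref{lem:finite} and Hensel's lemma, there are $A_2,A_3,A_4\in X(K)^\circ$ such that $\iota_{A_4}\iota_{A_3}\iota_{A_2}(Q')$ is defined and equal to $y'$. By part i) and Hensel's lemma, $A_i=\theta_P(t_i)$ for some $t_i\in\OO^r$ at which $\theta_P$ is defined. Then $\Theta_P$ is regular at $(t;Q)$, with value $y$.
\end{proof}

\begin{lemma}\label{lem:subm}
Let $F$ be mild and nonsingular, $P\in X\setminus R$ and $y\in X$. For $t$ in a dense open subset of $\Aff^{2n+2}$, the point $Q=\varphi(\rho_P(t),y)$ is defined, and the map $t'\mapsto\varphi(\rho_P(t'),Q)$ is defined and smooth at $t$, with value $y$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:dom}, for general $t$ the map $\rho_P$ is smooth at $t$, and $A=\rho_P(t)$ is general in the sense of (F1). The open set $\{A':(A',Q)\in\Omega\}$ contains $A$ and $y$. It is smooth over the space of lines through $\pi(Q)$, and its fibres are open in the curves $E_\ell$. The map $A'\mapsto2A'-Q$ preserves each $E_\ell$ and is \'etale on it. Hence it is \'etale at $A$.
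\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We take $Z$ as above and $M_0$ as in Lemma \ref{lem:finite}. By 1), $F$ is mild over $k$. By 2), there is a point $P\in X(k)\setminus R$. Write $k_S=\prod_{v\in S}k_v$.

Let $y\in\Sigma$. Choose $t\in k^{2n+2}$ such that Lemma \ref{lem:subm} applies to each component of $y$. The point $Q=\iota_{\rho_P(t)}(y)$ lies in $\Sigma$, since $\iota_{\rho_P(t)}$ is defined over $k$ and continuous at $y$. The map
$$(Q',t')\mapsto\bigl(Q',\varphi(\rho_P(t'),Q')\bigr)$$
is smooth at $(Q,t)$. So its image on $k_S$-points contains a product $U\times U'$ of neighbourhoods of $Q$ and $y$. Choose $Q'\in U\cap X(k)$. Approximating $t'$ by points of $k^{2n+2}$, we get $U'\subset\Sigma$. So $\Sigma$ is open.

For the second assertion, by induction on the number of places it is enough to prove the following. Let $y\in X(k)$, let $S_1\supset S$ be a finite set of places, let $v\notin S_1$, and let $U\subset X(k_v)$ be a nonempty open set. Then $U$ contains a rational point which is arbitrarily close to $y$ at the places of $S_1$.

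By 2), choose $P\in X(k)$ whose reduction modulo $v$ has $w\neq0$. The map $\theta_P$ is dominant, so its values at points of $k^r$ are Zariski dense. Choose $t_5,t_4,\dots,t_1\in k^r$ in this order, each of them general, and put
$$Q=\iota_{\theta_P(t_1)}\circ\dots\circ\iota_{\theta_P(t_5)}(y).$$
By (F1), $Q$ lies in $X(k)\setminus R$, and $\Theta_P$ is regular at $(t;Q)$ with value $y$. By Lemma \ref{lem:five} there is $t_v\in k_v^{5r}$ such that $\Theta_P$ is regular at $(t_v;Q)$ with value in $U$. Take $t'\in k^{5r}$ close to $t$ at the places of $S_1$ and close to $t_v$ at $v$. Then $\Theta_P(t';Q)$ is the required point.
\end{proof}

\begin{corollary}\label{cor:crit}
Under the assumptions of Theorem \ref{thm:A}, if $X(k)$ is dense in $\prod_{v\in S}X(k_v)$, then $X$ satisfies weak approximation.
\end{corollary}

\section{Applications}

We now take $k=\Q$ and show that the assumptions of Corollary \ref{cor:crit} hold for most locally soluble $X_F$.

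For an integer $M\geq2$, let $S=S_M$ consist of $\infty$ and the primes $p\leq M$. Put
$$\Q_S=\prod_{v\in S}\Q_v,\qquad V_S=V(\R)\times\prod_{p\leq M}V(\Z_p).$$
For $F\in V(\Z)$ and $H\geq1$, let $F^H\in V_S$ have the component $F/H$ at $\infty$ and the component $F$ at each $p$. We identify $X_F(\Q_S)$ with $X_{F^H}(\Q_S)\subset\LL(\Q_S)$ by dividing $w$ by $\sqrt H$ at the real place. This identification commutes with $\gamma$ and $\varphi$.

A \emph{box} $\BB\subset V_S$ is the product of a closed cube in $V(\R)$ and a congruence class modulo an integer $q$ whose prime factors lie in $S$. We write $\BB(H)$ for the set of $F\in V(\Z)$ with $F^H\in\BB$.

\begin{proposition}\label{prop:moment}
Let $F_0\in V_S$ have nonsingular components, and let $U\subset\LL(\Q_S)$ be an open set which meets $X_{F_0}(\Q_S)$. Call $F$ \emph{exceptional} unless $X_F$ has two rational points $(x,w)$ and $(y,w')$ in $U$, with $x,y\in\Z^{n+1}$ primitive, such that $w$ and $w'$ have no common prime factor $p>M$. Then $F_0$ has a neighbourhood $\UU$ such that, for every box $\BB\subset\UU$, the proportion of exceptional forms in $\BB(H)$ is at most $16/M+o(1)$ as $H\to\infty$.
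\end{proposition}

\begin{proof}
The implied constants below may depend on all the data except $H$, $F$, $x$ and $y$.

\emph{Step 1. The counting function.}
Choose $(x_v,w_v)_{v\in S}\in U\cap X_{F_0}(\Q_S)$ with all $w_v\neq0$ and with $x_p\in\Z_p^{n+1}$ primitive. Replacing $U$ by its image under $w\mapsto-w$ if necessary, we may assume that $w_\infty>0$. Let $m_0$ be a product of large powers of the primes $p\leq M$, with $v_p(m_0)>v_p(2w_p)$. Choose $x_*\in\Z^{n+1}$ and $w_*\in\Z$ congruent to $x_p$ and $w_p$ modulo $m_0^2\Z_p$ for all $p\leq M$.

Let $C$ be a small ball around $x_\infty$, and let $\UU$ be a small neighbourhood of $F_0$ contained in its congruence class modulo $m_0^2$. Put $T=H^{1/3}$. Let $\Pts$ be the set of primitive $x\in\Z^{n+1}\cap TC$ with $x\equiv x_*\bmod m_0^2$. Then $\#\Pts\asymp T^{n+1}$, and distinct elements of $\Pts$ are not proportional. If $F^H\in\UU$ and $x\in\Pts$, then $F(x)$ is positive, $F(x)\asymp HT^4$, and $F(x)\equiv w_*^2\bmod m_0^2$. If moreover $F(x)=w^2$ with $w>0$ and $w\equiv w_*\bmod m_0$, then $(x,w)\in U$.

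For an integer $a$, put $s(a)=2w$ if $a=w^2$ with $w>0$ and $w\equiv w_*\bmod m_0$, and put $s(a)=0$ otherwise. Define
$$\NN(F)=\sum_{x\in\Pts}s(F(x)).$$
Fix a box $\BB\subset\UU$. Its modulus $q$ is a multiple of $m_0^2$. Let $\E$ denote the mean over $F\in\BB(H)$.

\emph{Step 2. The mean of $s$ on a progression.}
Put $J=\lceil H^{3/4}T^2\rceil$. Let $m\ll T^2$ be a multiple of $m_0^2$, and let $m'$ be its largest divisor prime to $m_0$. Let $a>0$ with $a\asymp HT^4$ and $a\equiv w_*^2\bmod m_0^2$. We claim that
\begin{equation}\label{eq:mean}
\frac1J\sum_{0\leq j<J}s(a+jm)=\Lambda\,\nu(a,m')\bigl(1+O(H^{-1/4})\bigr),
\end{equation}
where $\Lambda=\prod_{p\leq M}|2w_p|_p^{-1}$ and $\nu(a,m')$ is the number of square roots of $a$ modulo $m'$.

The integers $w>0$ in a given class modulo $m$ with $a\leq w^2<a+Jm$ form a progression with $\asymp H^{1/4}$ terms. The sum of $2w$ over this progression is $J+O(H^{1/2}T^2)$. It remains to count the classes $w\bmod m$ with $w\equiv w_*\bmod m_0$ and $w^2\equiv a\bmod m$. For $p\leq M$, squaring maps $w_*+m_0\Z_p$ bijectively onto $w_*^2+2w_*m_0\Z_p$ and multiplies distances by $|2w_p|_p$. The image contains $a+m\Z_p$. So the number of classes is $\Lambda\,\nu(a,m')$, which gives \eqref{eq:mean}.

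\emph{Step 3. Small forms with prescribed values.}
Let $x\neq y$ be in $\Pts$. Let $g=g(x,y)$ be the greatest common divisor of the minors $x_iy_j-x_jy_i$, so that $1\leq g\leq|x\wedge y|\ll T^2$. In a suitable basis of $\Z^{n+1}$ we have $x=e_0$ and $y=\lambda e_0+ge_1$, with $\lambda$ prime to $g$. It follows that the image of $V(\Z)$ under $G\mapsto(G(x),G(y))$ is
$$\{(\alpha,\beta)\in\Z^2:\ \beta\equiv\lambda^4\alpha\bmod g\}.$$
We claim that each such pair with $0\leq\alpha,\beta<gJ$ is the image of a form $G_{\alpha,\beta}\in V(\Z)$ with $|G_{\alpha,\beta}|\ll H^{3/4}$.

There is a real linear form of norm $|y|/|x\wedge y|$ with value $1$ at $x$ and value $0$ at $y$. Multiply it by $(\langle x,\cdot\rangle/|x|^2)^3$. This gives a real quartic form of size $O(1/(gT^2))$ with the same values. By symmetry, $(\alpha,\beta)$ has a real preimage of size $O(J/T^2)=O(H^{3/4})$. The real quartic forms vanishing at $x$ and $y$ are spanned by the products of a linear form vanishing at $x$, a linear form vanishing at $y$, and a quadratic monomial. The linear forms vanishing at $x$ are spanned by integral ones of size $O(T)$, and the same holds for $y$. So the kernel is spanned over $\R$ by integral forms of size $O(T^2)=O(H^{2/3})$. By adding an integral combination of these to any integral preimage, we bring it within $O(H^{2/3})$ of the real preimage. This proves the claim.

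\emph{Step 4. The moments.}
Let $\BB^+(H)$ and $\BB^-(H)$ be obtained from $\BB(H)$ by enlarging and shrinking the real cube by $H^{4/5}$ on each side. Their cardinalities are $(1+o(1))\#\BB(H)$. For a function $f\geq0$ and a form $G\in V(\Z)$ with $|G|\ll H^{3/4}$, we have, for large $H$,
\begin{equation}\label{eq:shift}
\sum_{F\in\BB^-(H)}f(F+qG)\ \leq\sum_{F\in\BB(H)}f(F)\ \leq\sum_{F\in\BB^+(H)}f(F+qG).
\end{equation}

Take $f(F)=s(F(x))$. By Step 3, each of the values $G(x)=0,1,\dots,J-1$ is taken by such a form $G$. Averaging \eqref{eq:shift} over these $J$ forms and using \eqref{eq:mean} with $m=q$, we get
\begin{equation}\label{eq:first}
\E\,s(F(x))=\Lambda+o(1).
\end{equation}

Now take $f(F)=s(F(x))s(F(y))$ with $x\neq y$, and average \eqref{eq:shift} over the forms $G_{\alpha,\beta}$. Let $g'$ be the largest divisor of $g$ prime to $m_0$. Fix $F\in\BB^+(H)$ and the class of $\alpha$ modulo $g$. Then
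$$a=F(x)+q\alpha\quad\text{and}\quad b=F(y)+q\beta$$
run independently through progressions of $J$ terms with difference $m=qg$. We have $b\equiv\lambda^4a\bmod g$, so $\nu(b,g')=\nu(a,g')$. As the class of $\alpha$ varies, $a$ is equidistributed modulo $g'$. Since $g'$ is odd,
$$\frac1{g'}\sum_{a\bmod g'}\nu(a,g')^2=\frac1{g'}\#\{(i,j)\in(\Z/g')^2:\ ij=0\}\leq\tau(g'),$$
where $\tau$ is the number of divisors. So \eqref{eq:mean} gives
\begin{equation}\label{eq:second}
\E\,s(F(x))s(F(y))\leq(\Lambda^2+o(1))\,\tau(g').
\end{equation}

Let $f_{x,y}(F)=s(F(x))s(F(y))$ if $F(x)$ and $F(y)$ have a common prime factor $p>M$, and let $f_{x,y}(F)=0$ otherwise. We claim that
\begin{equation}\label{eq:common}
\E\,f_{x,y}\leq\Lambda^2/M+o(1)\qquad\text{if }g'=1 .
\end{equation}
We repeat the last computation. The square roots $w$ and $w'$ of $a$ and $b$ run independently through progressions of $\asymp H^{1/4}$ terms, whose difference $qg$ has no prime factor $p>M$. On each progression the weight $2w$ is constant up to a factor $1+o(1)$. The proportion of pairs $(w,w')$ with a common prime factor $M<p\leq H^{1/4}$ is at most
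$$\sum_{M<p\leq H^{1/4}}\Bigl(\frac1p+O(H^{-1/4})\Bigr)^2\leq\frac1M+o(1).$$
Each $w$ has $O(1)$ prime factors $p>H^{1/4}$, and each of these divides $O(1)$ terms $w'$. So the larger primes contribute a proportion $o(1)$. This proves \eqref{eq:common}.

\emph{Step 5. The sum over pairs.}
We claim that
\begin{equation}\label{eq:pairs}
\sum_{x\neq y\in\Pts}(\tau(g')-1)\leq\Bigl(\frac1M+o(1)\Bigr)(\#\Pts)^2 .
\end{equation}
The left side is the sum, over the integers $d>1$ prime to $m_0$, of the number of pairs with $d\mid g$. All these $d$ exceed $M$. For fixed $d$, the set $\Pts$ is asymptotically equidistributed in $\PP^n(\Z/d)$. So the proportion of pairs with $d\mid g$ is at most $d^{-n}+o(1)$, and $\sum_{d>M}d^{-n}\leq1/M$.

To sum over $d$ we need a uniform bound. A pair with $d\mid g$ lies in a primitive lattice $\Pi\subset\Z^{n+1}$ of rank two, with $\det\Pi=|x\wedge y|/g\ll T^2/d$. As $\Pi$ contains two independent vectors of length $O(T)$, it has $O(T^2/\det\Pi)$ points of length $O(T)$. By Schmidt's theorem (\cite{Sch68}), there are $O(Y^{n+1})$ primitive lattices of rank two in $\Z^{n+1}$ with determinant at most $Y$. Summing over dyadic ranges of the determinant, we find $O(T^{2n+2}/d^{n-1})$ pairs. Since $\sum d^{1-n}$ converges, \eqref{eq:pairs} follows by dominated convergence.

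\emph{Step 6. Conclusion.}
Put $\mu=\Lambda\,\#\Pts$. By \eqref{eq:first}, $\E\,\NN=(1+o(1))\mu$. The diagonal terms satisfy
$$\sum_{x\in\Pts}\E\,s(F(x))^2\ll H^{1/2}T^2\,\#\Pts=o(\mu^2),$$
because $\#\Pts\gg T^4=H^{2/3}T^2$. By \eqref{eq:second} and \eqref{eq:pairs}, we get $\E(\NN-\mu)^2\leq(1/M+o(1))\mu^2$. So the proportion of forms with $\NN(F)<\mu/2$ is at most $4/M+o(1)$.

If $F$ is exceptional, then
$$\NN(F)^2=\sum_xs(F(x))^2+\sum_{x\neq y}f_{x,y}(F).$$
We bound the mean of the right side over all of $\BB(H)$. For $g'=1$ we use \eqref{eq:common}. For $g'>1$ we use \eqref{eq:second}, the inequality $\tau(g')\leq2(\tau(g')-1)$, and \eqref{eq:pairs}. The mean is at most $(3/M+o(1))\mu^2$. So the proportion of exceptional forms with $\NN(F)\geq\mu/2$ is at most $12/M+o(1)$. Adding the two bounds gives the proposition.
\end{proof}

We will pass from boxes to larger sets in the following way. Let $\mathcal C\subset V_S$ be compact. Let $\mathcal C^{\rm sol}$ be the set of $F_0\in\mathcal C$ with $X_{F_0}(\Q_S)\neq\emptyset$; it is compact, since $\XX\to V$ is proper. The set of $F_0\in V_S$ having a component which is singular or lies in $Z$ is closed and has measure zero. The points $F^H$ become equidistributed in $V_S$. So for every $\varepsilon>0$ there is a compact set
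$$\mathcal C_\varepsilon\subset\mathcal C^{\rm sol},$$
all of whose points have mild nonsingular components, such that at most $(\varepsilon+o(1))H^N$ forms $F$ have $F^H\in\mathcal C^{\rm sol}\setminus\mathcal C_\varepsilon$. Given a neighbourhood of each point of $\mathcal C_\varepsilon$, we can cover $\mathcal C_\varepsilon$ by finitely many boxes of a fine grid, each contained in one of these neighbourhoods. Their total measure is bounded in terms of the real projection of $\mathcal C$ alone.

\begin{corollary}\label{cor:zero}
Let $F_0$ and $U$ be as in Proposition \ref{prop:moment}. Then $F_0$ has a neighbourhood $\UU$ such that only $o(H^N)$ forms $F\in V(\Z)$ satisfy
$$F^H\in\UU,\qquad X_F(\A_\Q)\neq\emptyset,\qquad X_F(\Q)\cap U=\emptyset .$$
\end{corollary}

\begin{proof}
By the implicit function theorem, $F_0$ has a compact neighbourhood $\UU$ such that $U$ meets $X_{F_1}(\Q_S)$ for all $F_1\in\UU$. Let $M'>M$, and put
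$$\mathcal C=\UU\times\prod_{M<p\leq M'}V(\Z_p),\qquad U'=U\times\prod_{M<p\leq M'}\LL(\Q_p).$$
Apply Proposition \ref{prop:moment}, with $M'$ and $U'$, at each point of $\mathcal C_\varepsilon$. The number of forms in question is at most $(O_{\UU}(1/M')+\varepsilon+o(1))H^N$. Here $M'$ and $\varepsilon$ are arbitrary.
\end{proof}

The next lemma shows that finitely many well placed rational points force density at the places of $S$, uniformly in $F$.

\begin{lemma}\label{lem:uniform}
Let $F_0\in V_S$ have mild nonsingular components, with $X_{F_0}(\Q_S)\neq\emptyset$. There are a neighbourhood $\UU$ of $F_0$ and finitely many open sets $U_1,\dots,U_l\subset\LL(\Q_S)$, each meeting $X_{F_0}(\Q_S)$, with the following property. If $F^H\in\UU$ and $X_F(\Q)$ meets every $U_i$, then $X_F(\Q)$ is dense in $X_F(\Q_S)$.
\end{lemma}

\begin{proof}
Choose $P\in X_{F_0}(\Q_S)$ with no component in $R$. Let $y\in X_{F_0}(\Q_S)$, and choose $t$ and $Q$ as in Lemma \ref{lem:subm} at each place of $S$. Consider the map
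$$(\XX\times_V\XX)\times\Aff^{2n+2}\dashrightarrow\XX\times_V\XX\times_V\XX,\qquad (P',Q',t')\mapsto\bigl(P',Q',\varphi(\rho_{P'}(t'),Q')\bigr).$$
It is defined and smooth at $(P,Q,t)$, with value $(P,Q,y)$. So there are a neighbourhood $\UU_y$ of $F_0$ and neighbourhoods $U_y,U'_y,U''_y\subset\LL(\Q_S)$ of $P,Q,y$ such that, for $F_1\in\UU_y$, the image of this map on $\Q_S$-points contains all triples of points of $X_{F_1}(\Q_S)$ lying in $U_y\times U'_y\times U''_y$.

Suppose that $F^H\in\UU_y$ and that $X_F$ has rational points $P'\in U_y$ and $Q'\in U'_y$. Every point of $X_F(\Q_S)\cap U''_y$ is of the form $\varphi(\rho_{P'}(t'),Q')$ with $t'\in\Q_S^{2n+2}$. Approximating $t'$ by rational vectors, we see that it is a limit of rational points.

Finitely many of the sets $U''_y$ cover the compact set $X_{F_0}(\Q_S)$. By properness, they also cover $X_{F_1}(\Q_S)$ for all $F_1$ near $F_0$. We take the corresponding sets $U_y$ and $U'_y$ as the $U_i$, and take $\UU$ small enough.
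\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We use Ekedahl's sieve (\cite{Eke91}, \cite[Lemma 21]{PS99}). Since $Z_\Q$ has codimension at least $2$, it says that there is a function $\eta(M)$, tending to $0$ as $M\to\infty$, such that at most $(\eta(M)+o(1))H^N$ forms with $|F|\leq H$ reduce into $Z$ modulo some prime $p>M$.

Fix $M\geq M_0$ and $\varepsilon>0$, and let $\mathcal C=[-1,1]^N\times\prod_{p\leq M}V(\Z_p)$. There are only $o(H^N)$ singular forms with $|F|\leq H$, and there is nothing to prove if $X_F(\A_\Q)=\emptyset$. From the remaining forms we discard the following ones.

a) The forms which reduce into $Z$ modulo some $p>M$. There are at most $(\eta(M)+o(1))H^N$ of them.

b) The forms with $F^H\notin\mathcal C_\varepsilon$. There are at most $(\varepsilon+o(1))H^N$ of them.

c) The forms with $F^H\in\mathcal C_\varepsilon$ which are exceptional for $U=\LL(\Q_S)$. By Proposition \ref{prop:moment}, there are at most $(O_n(1/M)+o(1))H^N$ of them.

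d) The forms with $F^H\in\mathcal C_\varepsilon$ for which $X_F(\Q)$ is not dense in $X_F(\Q_S)$. By Lemma \ref{lem:uniform}, and Corollary \ref{cor:zero} applied to each $U_i$, every point of $\mathcal C_\varepsilon$ has a neighbourhood which accounts for only $o(H^N)$ such forms. By compactness there are $o(H^N)$ in all.

Let $F$ be a form which has not been discarded. Condition 1) of Theorem \ref{thm:A} holds by a). By c), there are two rational points $(x,w)$ and $(y,w')$, with $x,y$ primitive, such that no prime $p>M$ divides both $w$ and $w'$. So condition 2) holds. By d) and Corollary \ref{cor:crit}, $X_F$ satisfies weak approximation. Letting $\varepsilon\to0$ and $M\to\infty$, we obtain the first assertion.

For the second assertion, let $\delta_p$ be the measure of the set of $F\in V(\Z_p)$ with $X_F(\Q_p)\neq\emptyset$. This set has boundary of measure zero. It contains the open set where $F(1,0,\dots,0)$ is a nonzero square, so $\delta_p>0$. The same remarks apply at the real place. If $p>M_0$ and $F$ does not reduce into $Z$ modulo $p$, then $X_F(\Q_p)\neq\emptyset$ by part i) of Lemma \ref{lem:finite}. Hence $\delta_p=1-O(p^{-2})$. By Ekedahl's sieve, the density of locally soluble forms is the product of the local densities, and this product is positive.
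\end{proof}

\begin{example}
Let $F_0=\frac12x_0^4-\sum_{i=1}^n(x_i^2-x_0^2)^2$. This form is nonsingular, and $X_{F_0}(\R)$ is a disjoint union of $2^n$ spheres. The same is true for all real forms in a neighbourhood $\UU$ of $F_0$. As in the last paragraph of the proof, a positive proportion of the integral forms in $H\UU$ are locally soluble. By Theorem \ref{thm:B}, for almost all of these the rational points are dense on each of the $2^n$ spheres, and they remain so when any finite set of nonempty open $p$-adic conditions, at distinct primes, is imposed.
\end{example}

\begin{thebibliography}{DSW24}

\bibitem[Ax68]{Ax68} J. Ax, \emph{The elementary theory of finite fields}, Ann. of Math. 88 (1968), 239--271.

\bibitem[BLS23]{BLS23} T. Browning, P. Le Boudec and W. Sawin, \emph{The Hasse principle for random Fano hypersurfaces}, Ann. of Math. 197 (2023), 1115--1203.

\bibitem[CT03]{CT03} J.-L. Colliot-Th\'el\`ene, \emph{Points rationnels sur les fibrations}, in: Higher dimensional varieties and rational points, Bolyai Soc. Math. Stud. 12, Springer, 2003, 171--221.

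\bibitem[CTS87]{CTS87} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{La descente sur les vari\'et\'es rationnelles, II}, Duke Math. J. 54 (1987), 375--492.

\bibitem[CZ17]{CZ17} P. Corvaja and U. Zannier, \emph{On the Hilbert property and the fundamental group of algebraic varieties}, Math. Z. 286 (2017), 579--602.

\bibitem[DSW24]{DSW24} J. Demeio, S. Streeter and R. Winter, \emph{Weak weak approximation and the Hilbert property for degree 2 del Pezzo surfaces}, Proc. Lond. Math. Soc. 128 (2024).

\bibitem[DW26]{DW26} Y. Diao and L. Wurzinger, \emph{Forms and polynomial covers in many variables}, arXiv:2611.33114.

\bibitem[Dim92]{Dim92} A. Dimca, \emph{Singularities and topology of hypersurfaces}, Springer, 1992.

\bibitem[Eke91]{Eke91} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. 40 (1991), 53--59.

\bibitem[FY26]{FY26} D. Flores Galiote and K. Yeon, \emph{On weighted forms in many variables}, arXiv:2608.28774.

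\bibitem[FS26]{FS26} C. Frei and E. Sofos, \emph{Random conic bundle surfaces satisfy the Hasse principle}, arXiv:2604.07047.

\bibitem[HS13]{HS13} D. Harari and A. N. Skorobogatov, \emph{Descent theory for open varieties}, in: Torsors, \'etale homotopy and applications to rational points, Cambridge Univ. Press, 2013, 250--279.

\bibitem[Jou83]{Jou83} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progr. Math. 42, Birkh\"auser, 1983.

\bibitem[Man86]{Man86} Yu. I. Manin, \emph{Cubic forms}, 2nd ed., North-Holland, 1986.

\bibitem[PS99]{PS99} B. Poonen and M. Stoll, \emph{The Cassels--Tate pairing on polarized abelian varieties}, Ann. of Math. 150 (1999), 1109--1149.

\bibitem[PV04]{PV04} B. Poonen and J. F. Voloch, \emph{Random Diophantine equations}, in: Arithmetic of higher-dimensional algebraic varieties, Progr. Math. 226, Birkh\"auser, 2004, 175--184.

\bibitem[STV14]{STV14} C. Salgado, D. Testa and A. V\'arilly-Alvarado, \emph{On the unirationality of del Pezzo surfaces of degree 2}, J. Lond. Math. Soc. 90 (2014), 121--139.

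\bibitem[Sch68]{Sch68} W. M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. 35 (1968), 327--339.

\bibitem[SD01]{SD01} P. Swinnerton-Dyer, \emph{Weak approximation and $R$-equivalence on cubic surfaces}, in: Rational points on algebraic varieties, Progr. Math. 199, Birkh\"auser, 2001, 357--404.

\bibitem[Voi15]{Voi15} C. Voisin, \emph{Unirational threefolds with no universal codimension 2 cycle}, Invent. Math. 201 (2015), 207--237.

\bibitem[Wei16]{Wei16} D. Wei, \emph{Open descent and strong approximation}, arXiv preprint, 2016.

\bibitem[Wei26]{Wei26} D. Wei, \emph{Intersections of two quadrics in $\mathbf P^5$ and $\mathbf P^6$}, arXiv:2612.12782.

\end{thebibliography}

\end{document}
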